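\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\ep{\varepsilon}
\def\R{{\mathbb R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Metric completion of $\Diff(M)$]{Metric completion of $\Diff(M)$ for the right-invariant $H^1$ metric in dimension two and higher}
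\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the metric completion of the identity component of the diffeomorphism group of a closed manifold of dimension $n\geq 2$, for the right-invariant $H^1$ metric. For $n\geq3$, its points are described by the almost everywhere injective, approximately differentiable maps with invertible differential, together with a measurable lift of the differential to the universal cover of the frame bundle. For $n=2$, they also record how the particles are braided. We obtain a formula for the geodesic distance, exact up to multiplicative constants, which contains a converse to the Crippa--De Lellis estimate for compressible flows. We also show that the completion is never a geodesic space, and that even two smooth diffeomorphisms need not be joined in it by a shortest path.
\end{abstract}
\maketitle

\section{Introduction}
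Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$, and let $\Diff_0(M)$ be the group of smooth diffeomorphisms isotopic to the identity. The right-invariant $H^1$ distance on this group is the least action
\begin{equation}\label{EqDist}
\dist(\varphi_0,\varphi_1)^2=\inf\int_0^1\!\!\int_M |v_t|^2+\frac14(\dv v_t)^2+\frac14|\mathrm{d}v_t^\flat|^2\ud x\ud t
\end{equation}
of a smooth path from $\varphi_0$ to $\varphi_1$, where the velocity is given by $\partial_t\varphi_t=v_t\circ\varphi_t$. The inner integral is equivalent to the squared $H^1$ norm, and equals $\int|v|^2+\frac14|\nabla v|^2$ on a flat torus. The geodesic equation is the EPDiff equation, which is the $n$-dimensional version of the Camassa--Holm equation.

Michor and Mumford \cite{MM} proved that this distance separates points. By Jerrard and Maor \cite{JM}, $H^1$ is the weakest $H^s$ metric with this property when $n\geq2$. For $s>n/2+1$, Bruveris and Vialard \cite{BV} showed that the $H^s$ diffeomorphisms form a complete space with minimizing geodesics. The $H^1$ metric is incomplete, and one would like to know which deformations can be reached with finite action. In dimension one, this was studied in \cite{BBM} for the homogeneous metric, and by Di Marino, Natale, Tahraoui and Vialard \cite{DNTV} for \eqref{EqDist}. The latter extend the distance to the nondecreasing maps of the interval and obtain a complete space in which minimizers exist.\footnote{Completion means Cauchy completion throughout. On the interval it consists of the absolutely continuous maps in the space of \cite{DNTV}, because $\sqrt{\partial_x\varphi}$ converges in $L^2$ along Cauchy sequences.} Their arguments depend on monotonicity. In higher dimension, a relaxation by measures on paths is available for the $H(\mathrm{div})$ metric \cite{GNV}, and Bauer and Maor \cite{BM} proved that the diameter for \eqref{EqDist} is finite on spheres. We know of no description of the completion for \eqref{EqDist} when $n\geq 2$, nor of matching upper and lower bounds for the distance. This article provides both.

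\emph{Strategy: } A flow of small action moves most particles as a diffeomorphism $C^1$-close to the identity would. This follows from the method of Crippa and De Lellis \cite{CDL} once the strongly compressed particles are discarded. Our main step is the converse: \emph{whatever an isotopy does on the remaining set can be undone with an action bounded by the volume of that set.} Thus the metric sees an isotopy only on sets of almost full measure. There it sees the final positions, the final differentials, and the homotopy classes of the framed braids traced by finitely many particles. We call \emph{Lusin braid} a collection of such data which, outside sets of arbitrarily small measure, comes from a $C^1$ isotopy (Definition \ref{DefLusin}). Lusin braids form a set $\cB(M)$, on which isotopies act by composition. In particular the group of loops $\Lambda=\pi_1(\Diff_0(M))$ acts on it.

\begin{theorem}[Completion]\label{ThCompletion}
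Associate with $\varphi\in\Diff_0(M)$ the braids of an isotopy from $\id$ to $\varphi^{-1}$. This map extends to a bijection from the metric completion of $\Diff_0(M)$ onto $\cB(M)/\Lambda$.

If $n\geq3$, then $\cB(M)$ is the set of all pairs $(\psi,\sigma)$, up to null sets, such that
\begin{itemize}
\item $\psi:M\to M$ is measurable, injective on a set of full measure, and approximately differentiable a.e.\ with invertible differential $D\psi$;
\item $\sigma$ is a measurable choice, for a.e.\ $x$, of a homotopy class of paths of frames from $(x,\mathrm{Id})$ to $(\psi(x),D\psi(x))$.
\end{itemize}
\end{theorem}

The map $\psi$ gives the label of the particle found at a given position, and the labels outside its image have been crushed. No continuity or integrability condition is left on $\psi$ or $D\psi$. This resembles Clarke's completion of the space of Riemannian metrics \cite{Clarke}, except that homotopy data survive here.

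In the next statement, $\cU$ is a fixed small $C^1$-neighborhood of the identity, $|\cdot|$ denotes volume, and $\simeq$ means that the braids agree.

\begin{theorem}[Distance]\label{ThDistance}
The distance of the completion is the quotient by $\Lambda$ of a complete distance $d$ on $\cB(M)$ which satisfies, with constants depending only on $M$,
\begin{equation}\label{EqFormula}
d(\beta,\beta')^2\asymp\inf\Big\{\|h-\id\|_{H^1}^2+|M\setminus K|\ :\ h\in\cU,\ K\text{ compact},\ \beta'\simeq\beta h\text{ on }K\Big\}.
\end{equation}
\end{theorem}

Finally, unlike in dimension one, completing the group does not produce minimizers.

\begin{theorem}[Minimizers]\label{ThNoGeodesic}
\begin{itemize}
\item[(a)] The completion contains two points at distance $\frac\pi2|M|^{1/2}$ which are not joined by a shortest path.
\item[(b)] If $\varphi\in\Diff_0(M)$ preserves volume and moves every point by more than $\pi$, then $\dist(\id,\varphi)=\pi|M|^{1/2}$, and no shortest path joins $\id$ to $\varphi$ in the completion.
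\end{itemize}
\end{theorem}

Part (b) applies to translations of large flat tori. Its closest predecessor is the nonexistence of smooth $H(\mathrm{div})$ minimizers on the two-torus, proved in \cite{GNV}.

\section{Flow estimates}

We embed $M$ isometrically in some $\R^N$ and write $C$ for constants depending only on $M$. Balls are geodesic balls of small radius.

Let $G$ be the universal cover of the identity component of the group of $C^1$ diffeomorphisms. Its elements $\Phi,\Psi,\Theta,S$ are homotopy classes of isotopies starting at $\id$, and we denote their endpoints by $\varphi,\psi,\theta,s$. By smoothing, the classes of smooth isotopies form a dense subgroup $G^\infty$, which is the universal cover of $\Diff_0(M)$. For $\Phi\in G^\infty$, let $\ell(\Phi)^2$ be the infimum of the action in the class $\Phi$. Equivalently, $\ell(\Phi)$ is the infimum of the length. Time reversal and concatenation give
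\begin{equation}\label{EqLength}
\begin{gathered}
\ell(\Phi^{-1})=\ell(\Phi),\qquad \ell(\Phi\Psi)\leq\ell(\Phi)+\ell(\Psi),\\
\dist(\varphi_0,\varphi_1)=\inf\{\ell(\Phi):\varphi=\varphi_1\circ\varphi_0^{-1}\}.
\end{gathered}
\end{equation}

Let $\cU$ be the set of maps $x\mapsto\exp_xw(x)$, where $w$ ranges over a small open ball in the space of $C^1$ vector fields. It is contractible, and the isotopies $\exp(tw)$ identify it with a neighborhood of $1$ in $G$. The length of these isotopies gives
\begin{equation}\label{EqSmall}
\ell(h)\leq C\|h-\id\|_{H^1}
\end{equation}
for smooth $h\in\cU$. Since $|\ell(\Phi)-\ell(\Psi)|\leq\ell(\Psi^{-1}\Phi)$, the function $\ell$ extends continuously to $G$. The extension is symmetric and subadditive, and satisfies \eqref{EqSmall} on $\cU$.

We will also use the square root of the Jacobian, as in \cite{KLMP}. Along a smooth path, $f_t=\sqrt{\Jac\varphi_t}$ stays on the sphere of radius $|M|^{1/2}$ in $L^2(M)$, and
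\begin{equation}\label{EqSphere}
\int_M(\partial_tf_t)^2\ud x=\frac14\int_M(\dv v_t)^2\ud x.
\end{equation}

\begin{definition}
For a finite set $F\subset M$, let $\Conf_F$ be the manifold of families $(y_x,A_x)_{x\in F}$, where the points $y_x\in M$ are distinct and the \emph{frames} $A_x:T_xM\to T_{y_x}M$ are linear isomorphisms. A \emph{braid} on $F$ is a homotopy class, with fixed endpoints, of paths in $\Conf_F$ starting at $(x,\mathrm{Id})_{x\in F}$. The braid $\beta_F(\Phi)$ of $\Phi\in G$ is the class of $t\mapsto(\varphi_t(x),D\varphi_t(x))_{x\in F}$. We write $\Phi\simeq\Psi$ on $K$ if $\beta_F(\Phi)=\beta_F(\Psi)$ for every finite $F\subset K$.
\end{definition}

Braids on $F$ are the points of a covering space of a component of $\Conf_F$, and $\beta_F$ is continuous on $G$. A product $\Theta\Phi\Theta'$ is represented by $\theta'_t$, followed by $\varphi_t\theta'$ and then by $\theta_t\varphi\theta'$. Therefore
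\begin{equation}\label{EqRule}
\Phi\simeq\Psi\text{ on }K\quad\Longrightarrow\quad\Theta\Phi\Theta'\simeq\Theta\Psi\Theta'\text{ on }\theta'^{-1}(K).
\end{equation}

The following classical fact says that braids are the only invariants of an isotopy of balls.

\begin{lemma}\label{ThBalls}
Let $B$ be a finite union of disjoint closed balls, with set of centers $F$.
\begin{itemize}
\item[(i)] If $\Phi,\Psi\in G^\infty$ satisfy $\varphi=\psi$ on $B$ and $\beta_F(\Phi)=\beta_F(\Psi)$, then $\Psi^{-1}\Phi$ is represented by an isotopy fixing $B$ pointwise. In particular $\Phi\simeq\Psi$ on $B$.
\item[(ii)] If $e:B\to M$ is a smooth embedding and $b$ is a braid on $F$ ending at the $1$-jet of $e$, there is $\Phi\in G^\infty$ with $\varphi=e$ on $B$ and $\beta_F(\Phi)=b$.
\end{itemize}
\end{lemma}
\begin{proof}
The restriction map $\Diff(M)\to\Emb(B,M)$ is a fibration, and the map $\Emb(B,M)\to\Conf_F$ given by the $1$-jet is a weak homotopy equivalence \cite{Palais,Cerf}. In (i), the restriction of $\Psi^{-1}\Phi$ is thus a contractible loop in $\Emb(B,M)$. Lifting a contraction deforms the isotopy into the fiber over the inclusion. In (ii), $b$ comes from a path in $\Emb(B,M)$ joining the inclusion to $e$, and we lift this path.
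\end{proof}

We say that $\Phi\in G^\infty$ is \emph{supported} in an open set $U$ if it is represented by an isotopy equal to the identity outside a compact subset of $U$. The next bound depends neither on the isotopy nor on the shape or topology of $U$.

\begin{proposition}[Volume bound]\label{ThVolume}
If $\Phi$ is supported in $U$, then $\ell(\Phi)\leq\pi|U|^{1/2}$.
\end{proposition}

The proof uses the constructions of Appendix \ref{SecAppendix}. We first squeeze the support close to a union of hypersurfaces, by projections in the spirit of Federer and Fleming \cite{FF}. This is paid for only once. We then cut the isotopy into an uncontrolled number of pieces, each of arbitrarily small cost.

\begin{proof}
\emph{A bound with some constant: } Let $L\subset U$ be a compact set supporting the isotopy. Let $r>0$ be small and let $F=\{c_1,\dots,c_m\}$ be a maximal $r$-separated subset of $L$. For $r_i\in(r,2r)$, the open balls $B_i=B(c_i,r_i)$ have a union $V$ with $L\subset V\subset U$. We choose the radii so that $X=\bigcup_i\partial B_i$ does not meet $F$. By Sard's theorem we may also require that, at each point of $X$, the spheres through that point have linearly independent normals. Each point of $X$ is then the center of a chart $\kappa:\{|x|<3\}\to M$ in which $X\subset\{x_1\cdots x_n=0\}$.

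Let $S_{i,\delta}$ be the expansion of $B_i$ given by Lemma \ref{ThRadial}, and set $S_\delta=S_{m,\delta}\cdots S_{1,\delta}$. Each ball meets at most $C$ others, so the balls split into at most $C+1$ families of disjoint balls. We number them family by family. The expansions of one family can be run simultaneously, and their actions add up. Hence
\begin{equation}\label{EqSqueeze}
\ell(S_\delta)\leq C|U|^{1/2}\qquad\text{for all }\delta.
\end{equation}

Let $P_i$ be the radial projection of $B_i\setminus\{c_i\}$ onto $\partial B_i$, extended by the identity outside $B_i$. It maps $M\setminus F$ continuously into itself, because $X\cap F=\emptyset$. As $\delta\to0$, the maps $s_\delta$ therefore converge to $P=P_m\circ\dots\circ P_1$, locally uniformly on $M\setminus F$. A point of $V\setminus F$ is moved by at least one of the successive projections, and lies in $X$ from then on. Thus $P(V\setminus F)\subset X$.

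By Lemma \ref{ThHoles}, we may assume that $\Phi$ is supported in $V\setminus F$, at an arbitrarily small cost. This set is covered by its open subsets $V\cap P^{-1}(\kappa(\{|x|<1\}))$. The fragmentation lemma \cite[Chapter 2]{Banyaga} states that a compactly supported isotopy is a finite product of isotopies, each compactly supported in a member of a given open cover. So $\Phi=\Phi_1\cdots\Phi_k$, where the support $L_j$ of $\Phi_j$ is compact in $V\setminus F$ and
\[
P(L_j)\subset Y_j:=\kappa_j(\{|x|\leq1,\ x_1\cdots x_n=0\}).
\]
This factorization does not depend on $\delta$. The conjugate $S_\delta\Phi_jS_\delta^{-1}$ has support in $s_\delta(L_j)$, which lies in any given neighborhood of $Y_j$ when $\delta$ is small. Lemma \ref{ThCone} gives $\ell(S_\delta\Phi_jS_\delta^{-1})\to0$. Since
\[
\ell(\Phi)\leq2\ell(S_\delta)+\sum_{j=1}^k\ell(S_\delta\Phi_jS_\delta^{-1}),
\]
we obtain $\ell(\Phi)\leq C|U|^{1/2}$ from \eqref{EqSqueeze}.

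\emph{The constant $\pi$: } Fill $U$, up to a volume less than $\ep$, by finitely many disjoint closed balls $\overline B(c_i,r_i)$ with $r_i<\ep$. Let now $S_\delta$ be their simultaneous expansion. Lemma \ref{ThRadial} gives
\begin{equation}\label{EqExpansion}
\ell(S_\delta)\leq\frac\pi2(1+C\ep)|U|^{1/2}.
\end{equation}
By Lemma \ref{ThHoles}, we may assume that the support of $\Phi$ avoids the centers. For small $\delta$, the conjugate $S_\delta\Phi S_\delta^{-1}$ is then supported in $U\setminus\bigcup_i\overline B(c_i,(1-\delta)r_i)$, which has volume less than $2\ep$. The first step yields $\ell(\Phi)\leq2\ell(S_\delta)+C\sqrt\ep$, and we let $\ep\to0$.
\end{proof}

We need this bound for isotopies which are known to be trivial only on a compact set, possibly with empty interior.

\begin{proposition}\label{ThUpper}
If $\Phi\in G$ and $\Phi\simeq1$ on a compact set $K$, then $\ell(\Phi)\leq\pi|M\setminus K|^{1/2}$.
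\end{proposition}
\begin{proof}
Near $K$ we have $\varphi=\exp w$, where $w$ is $C^1$ and its $1$-jet vanishes on $K$. Let $\omega(r)$ be the supremum of $|\nabla w|$ on the $r$-neighborhood of $K$, so that $\omega(r)\to0$ as $r\to0$.

Fix a small $\eta>0$. By Vitali's theorem, $K$ is covered up to a volume $\eta$ by finitely many disjoint closed balls $\overline B(x_i,r_i)$ with $x_i\in K$ and $r_i<r$. On such a ball, $|w|\leq\omega(r)r_i$. Take cutoffs $\chi_i$ supported in $B(x_i,r_i)$, equal to $1$ on $B(x_i,(1-\eta)r_i)$, with $|\nabla\chi_i|\leq C/(\eta r_i)$. Then $h=\exp(\sum_i\chi_iw)$ satisfies $\|h-\id\|_{C^1}\leq C\omega(r)/\eta$, so $h\in\cU$ for small $r$.

The class $h^{-1}\Phi$ has a trivial braid on $\{x_i\}$, and its endpoint is the identity on the balls $B(x_i,(1-\eta)r_i)$. It is therefore a limit of classes in $G^\infty$ with a trivial braid on $\{x_i\}$, whose endpoints are the identity on the balls $\overline B(x_i,(1-2\eta)r_i)$. By Lemma \ref{ThBalls}(i), these classes are supported in $M\setminus\bigcup_i\overline B(x_i,(1-3\eta)r_i)$. Proposition \ref{ThVolume} and \eqref{EqSmall} give
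\[
\ell(\Phi)\leq C\omega(r)/\eta+\pi\big(|M\setminus K|+C\eta\big)^{1/2}.
\]
Let $r\to0$ and then $\eta\to0$.
\end{proof}

The opposite bound adapts the Lipschitz estimate of \cite{CDL}. The usual assumption of bounded compression is replaced by \eqref{EqSphere}, and we follow the whole isotopy in order to control its braids.

\begin{proposition}\label{ThLower}
There is $\lambda_0>0$, depending only on $M$, with the following property. For $\Phi\in G$, $a>\ell(\Phi)$ and $0<\lambda\leq\lambda_0$, there are $h\in\cU$ and a compact set $K$ such that $\Phi\simeq h$ on $K$ and
\begin{equation}\label{EqLower}
\|h-\id\|_{C^1}\leq C\lambda,\qquad\|h-\id\|_{H^1}\leq Ca,\qquad|M\setminus K|\leq Ca^2/\lambda^2.
\end{equation}
\end{proposition}
\begin{proof}
We can write $\Phi=\Phi'k$ with $\Phi'\in G^\infty$, $\ell(\Phi')<a$, $k\in\cU$ and $\|k-\id\|_{C^1}\leq\min(a,\lambda)$. If $(h,K)$ works for $\Phi'$, then $(hk,k^{-1}(K))$ works for $\Phi$ with a larger constant. So we assume that $\Phi$ is represented by a smooth isotopy $\varphi_t$ of action less than $a^2$.

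\emph{The good set: } Let $A$ be the set where $\int_0^1(\partial_tf_t)^2\ud t\leq1/4$. By \eqref{EqSphere},
\begin{equation}\label{EqGoodSet}
|M\setminus A|\leq4a^2,\qquad\Jac\varphi_t\geq1/4\ \text{ on }A\text{ for all }t.
\end{equation}
Let $g_t$ be the Hardy--Littlewood maximal function of $|v_t|+|Dv_t|$, where $v_t$ is regarded as a map to $\R^N$. Then $\|g_t\|_{L^2}\leq C\|v_t\|_{H^1}$, and for all $y,z\in M$ (see \cite{Hajlasz,CDL})
\[
|v_t(y)|+|Dv_t(y)|\leq g_t(y),\qquad|v_t(y)-v_t(z)|\leq C\big(g_t(y)+g_t(z)\big)|y-z|.
\]
The function $q(x)=\int_0^1g_t(\varphi_t(x))\ud t$ is lower semicontinuous, and \eqref{EqGoodSet} gives
\[
\int_Aq^2\ud x\leq4\int_0^1\|g_t\|_{L^2}^2\ud t\leq Ca^2.
\]
Hence $K=\{x\in A:q(x)\leq\lambda\}$ is compact and $|M\setminus K|\leq Ca^2/\lambda^2$. Set $u_t=\varphi_t-\id$. For $x,y\in K$, Gronwall's lemma gives
\begin{equation}\label{EqGronwall}
|u_t(x)|+|Du_t(x)|\leq Cq(x),\qquad|u_t(x)-u_t(y)|\leq C\lambda|x-y|.
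\end{equation}

\emph{Extension of the isotopy: } Whitney's construction \cite{Whitney34} provides a linear operator $E$ on $C^1(M,\R^N)$ such that $Eu$ and $u$ have the same $1$-jet on $K$, and
\[
\|Eu\|_{C^1}\leq C\Big(\sup_K\big(|u|+|Du|\big)+\Lip(u|_K)\Big).
\]
The constant does not depend on $K$. Indeed, in a chart, $Eu$ is obtained off $K$ by gluing first order Taylor polynomials taken at nearest points of $K$. On a Whitney cube $Q$, the polynomials of adjacent cubes differ by at most the right-hand side times $\operatorname{diam}Q$. The charts are then combined by a fixed partition of unity.

Let $\Pi$ be the nearest point projection onto $M$, and set $h_t=\Pi\circ(\id+Eu_t)$. By \eqref{EqGronwall}, $\|h_t-\id\|_{C^1}\leq C\lambda$. For small $\lambda_0$, this is a continuous path in $\cU$ starting at $\id$, so it represents the element $h=h_1$ of $\cU\subset G$. At every time, $h_t$ and $\varphi_t$ have the same $1$-jet on $K$. Thus $\Phi\simeq h$ on $K$. Finally,
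\[
\|h-\id\|_{H^1}^2\leq C\int_Kq^2\ud x+C\lambda^2|M\setminus K|\leq Ca^2.\qedhere
\]
\end{proof}

\section{Lusin braids and metric completion}

A Cauchy sequence may crush a set of labels of positive measure, but it cannot open a cavity, since its Jacobians converge in $L^1$. It is therefore the inverse maps that should converge. For them, the distance \eqref{EqLength} takes the left-invariant form $\ell(\Psi^{-1}\Psi')$.

\begin{definition}\label{DefLusin}
Let $\beta=(\beta_F)$ be a family of braids, indexed by the finite subsets $F$ of a set of full measure in $M$. An \emph{$\ep$-model} of $\beta$ is a pair $(\Psi,K)$, with $\Psi\in G$ and $K$ compact, such that $|M\setminus K|<\ep$ and $\beta_F=\beta_F(\Psi)$ for all finite $F\subset K$. The family is a \emph{Lusin braid} if it has an $\ep$-model for every $\ep>0$. We write $\beta\simeq\beta'$ on $K$ if $\beta_F=\beta'_F$ for all finite $F\subset K$. The set $\cB(M)$ consists of the Lusin braids, two of them being identified if they agree on a set of full measure.
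\end{definition}

Each $\Psi\in G$ defines a Lusin braid $\beta(\Psi)$. For $\Theta\in G$, let $(\beta\Theta)_F$ be the braid $\beta_F(\Theta)$ followed by $\beta_{\theta(F)}$, the frames being composed with $D\theta$. If $(\Psi,K)$ is a model of $\beta$, then $(\Psi\Theta,\theta^{-1}(K))$ is a model of $\beta\Theta$. So $G$ acts on $\cB(M)$.

By \eqref{EqRule} and Proposition \ref{ThUpper}, two $\ep$-models $\Psi_1,\Psi_2$ of the same $\beta$ satisfy $\ell(\Psi_1^{-1}\Psi_2)\leq\pi\sqrt{2\ep}$. We can therefore define a pseudodistance
\[
d(\beta,\beta')=\lim_{\ep\to0}\ell(\Psi_\ep^{-1}\Psi'_\ep),
\]
where $\Psi_\ep,\Psi'_\ep$ are any $\ep$-models of $\beta,\beta'$. It satisfies
\begin{equation}\label{EqModel}
d(\beta(\Psi),\beta(\Psi'))=\ell(\Psi^{-1}\Psi'),\qquad d(\beta,\beta(\Psi_\ep))\leq\pi\sqrt\ep.
\end{equation}
In particular, the braids of smooth isotopies are dense in $\cB(M)$.

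\begin{lemma}\label{ThFormula}
Formula \eqref{EqFormula} holds. Moreover, if $a>d(\beta,\beta')$ and $0<\lambda\leq\lambda_0$, there are $h\in\cU$ and a compact set $K$ satisfying \eqref{EqLower} such that $\beta'\simeq\beta h$ on $K$.
\end{lemma}
\begin{proof}
Take $\ep$-models $(\Psi,L)$ and $(\Psi',L')$ of $\beta$ and $\beta'$, and let $h\in\cU$. The complement of $L'\cap h^{-1}(L)$ has volume at most $C\ep$. On subsets of $L'\cap h^{-1}(L)$, the relations $\beta'\simeq\beta h$ and $\Psi^{-1}\Psi'\simeq h$ are equivalent. If $\beta'\simeq\beta h$ on $K$, then \eqref{EqSmall} and Proposition \ref{ThUpper} give
\[
\ell(\Psi^{-1}\Psi')\leq\ell(h)+\ell(h^{-1}\Psi^{-1}\Psi')\leq C\|h-\id\|_{H^1}+\pi\big(|M\setminus K|+C\ep\big)^{1/2}.
\]
This proves the upper bound for $d$. For the second assertion, choose $\ep\leq a^2$ so small that $\ell(\Psi^{-1}\Psi')<a$, and apply Proposition \ref{ThLower} to $\Psi^{-1}\Psi'$. The case $\lambda=\lambda_0$ gives the lower bound for $d$.
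\end{proof}

\begin{proposition}\label{ThComplete}
$(\cB(M),d)$ is a complete metric space.
\end{proposition}
\begin{proof}
\emph{Separation: } Suppose that $d(\beta,\beta')=0$. By Lemma \ref{ThFormula}, $\beta'\simeq\beta h_j$ on $L_j$, where $h_j\to\id$ in $C^1$ and $|M\setminus L_j|\to0$. Let $(\Psi_i,K_i)$ be $2^{-i}$-models of $\beta$. As $j\to\infty$, we have $\mathbf 1_{L_j}\to1$ and $\mathbf 1_{K_i}\circ h_j\to\mathbf 1_{K_i}$ in $L^1$ for each $i$. Along a subsequence, all these limits hold pointwise on a set $Z$ of full measure. We may assume that every point of $Z$ lies in $K_i$ for all large $i$.

Let $F\subset Z$ be finite, and fix $i$ with $F\subset K_i$. For large $j$, we have $F\subset L_j$ and $h_j(F)\subset K_i$. Hence
\[
\beta'_F=\beta_F(\Psi_ih_j)\longrightarrow\beta_F(\Psi_i)=\beta_F,
\]
and $\beta=\beta'$.

\emph{Completeness: } By density, it is enough to find a limit for $\beta(\Psi_k)$ when $\Psi_k\in G^\infty$ and $\ell(\Psi_k^{-1}\Psi_{k+1})<4^{-k}$. All indices below are large. Proposition \ref{ThLower} with $\lambda=2^{-k}$ gives
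\[
\Psi_{k+1}\simeq\Psi_kh_k\text{ on }K_k,\qquad\|h_k-\id\|_{C^1}\leq C2^{-k},\qquad|M\setminus K_k|\leq C4^{-k}.
\]
By the chain rule, $H_{j,m}=h_j\circ\dots\circ h_m$ satisfies $\|H_{j,m}-\id\|_{C^1}\leq C2^{-j}$. These maps are uniformly Lipschitz and $H_{j,m+1}=H_{j,m}\circ h_{m+1}$, so they converge uniformly as $m\to\infty$. They also converge in $C^1$. Indeed, for fixed $l$,
\[
DH_{j,m}=(DH_{j,l}\circ H_{l+1,m})\,DH_{l+1,m},
\]
where the first factor is bounded by $C$ and converges uniformly as $m\to\infty$, and the second is within $C2^{-l}$ of the identity. The limits $H_j\in\cU$ satisfy $\|H_j-\id\|_{C^1}\leq C2^{-j}$ and $H_j=h_jH_{j+1}$. By \eqref{EqRule},
\[
\Psi_{j+1}H_{j+1}\simeq\Psi_jH_j\quad\text{on }H_{j+1}^{-1}(K_j).
\]
The compact sets $L_j=\bigcup_{i=j}^{j}\bigcap_{k\geq i}H_{k+1}^{-1}(K_k)$ increase with $j$, and $|M\setminus L_j|\leq C4^{-j}$. Setting $\beta_F=\beta_F(\Psi_jH_j)$ for $F\subset L_j$ therefore defines a Lusin braid. By \eqref{EqModel} and \eqref{EqSmall}, $d(\beta,\beta(\Psi_j))\leq C2^{-j}$.
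\end{proof}

\begin{proof}[Proof of Theorems \ref{ThCompletion} and \ref{ThDistance}]
\emph{The quotient by loops: } The group $\Lambda$ is central in $G$. It thus acts on $\cB(M)$ by isometries, and $d(\beta,\beta\Gamma)=\ell(\Gamma)$ for $\Gamma\in\Lambda$. We claim that $\Gamma$ acts trivially if $\ell(\Gamma)$ is less than a positive constant.

In that case, Proposition \ref{ThLower} gives $\Gamma\simeq h=\exp w$ on a set $K$ of positive measure. Since $\Gamma$ ends at the identity, the $1$-jet of $w$ vanishes on $K$, so $\Gamma\simeq1$ on $K$. Hence for every $m$ there is a set $F$ of $m$ points such that $\beta_F(\Gamma)$ is trivial. The loop defining $\beta_F(\Gamma)$ depends continuously on $F$, and the configurations of $m$ points form a connected space because $n\geq2$. So $\beta_F(\Gamma)$ is trivial for all $F$, which proves the claim.

The orbits of $\Lambda$ are therefore uniformly discrete, hence closed, and $\cB(M)/\Lambda$ is a complete metric space. By \eqref{EqLength} and \eqref{EqModel}, the map $\varphi\mapsto\beta(\Phi^{-1})\Lambda$ is an isometric embedding of $\Diff_0(M)$ with dense image. Together with Lemma \ref{ThFormula}, this proves Theorem \ref{ThDistance} and the first part of Theorem \ref{ThCompletion}.

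\emph{The case $n\geq3$: } The manifold $\Conf_F$ is the complement, in $\prod_{x\in F}\Conf_{\{x\}}$, of finitely many submanifolds of codimension $n\geq3$. By general position, a braid on $F$ is the same as a family of one-point braids with distinct final positions. So a Lusin braid is determined by $\sigma(x)=\beta_{\{x\}}$. Let $\psi(x)$ be the final position of $\sigma(x)$. The models show that $(\psi,\sigma)$ has the properties listed in the theorem.

Conversely, let $(\psi,\sigma)$ be such a pair and let $\ep>0$. A map which is approximately differentiable a.e.\ agrees with a $C^1$ map outside a set of arbitrarily small measure \cite{Whitney51}. Using also Lusin's theorem, we find a compact set $K$ with $|M\setminus K|<\ep$, and a $C^1$ map $e$ from a neighborhood of $K$ to $M$, such that on $K$ the map $\psi$ is injective, $\sigma$ is continuous, $e=\psi$, and $De=D\psi$ is invertible. By compactness, $e$ is an embedding near $K$.

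One-point braids form a covering space of a component of the manifold of invertible $1$-jets. On a small ball centered at $x\in K$, the $1$-jet of $e$ thus has a unique continuous lift with value $\sigma(x)$ at $x$. If the ball is small enough, this lift agrees with $\sigma$ at all its points in $K$, by continuity. Vitali's theorem gives a finite disjoint union $B$ of such closed balls with $|K\setminus B|<\ep$.

Approximate $e$ in $C^1$ near $B$ by a smooth embedding $e'$ with the same $1$-jet at the centers. Then $e=e'\circ h$ on $B$, for some $h\in\cU$ whose $1$-jet at the centers is that of the identity. Lemma \ref{ThBalls}(ii) gives $\Psi'\in G^\infty$ which ends at $e'$ on $B$ and has the one-point braids $\sigma$ at the centers. Now $x\mapsto\beta_{\{x\}}(\Psi'h)$ is a continuous lift of the $1$-jet of $e$ on $B$. It equals $\sigma$ at the centers, hence on $K\cap B$. So $(\Psi'h,K\cap B)$ is a $2\ep$-model.
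\end{proof}

\begin{remark}[The completion is not a space of maps]
On a flat torus, turn a ball $k$ times in a fixed plane, and interpolate with the identity in a thin shell around it. The endpoint is the identity outside the shell. As the shell shrinks, these diffeomorphisms converge in the completion to a point with $\psi=\id$. If $n\geq3$, this point is the identity exactly when $k$ is even, since $\pi_1(SO(n))=\mathbb Z/2$. If $n=2$, different values of $k$ give different limits.
\end{remark}

\section{Minimizing geodesics need not exist}

The final positions of the one-point braids attach to each point $p$ of the completion a map $\psi$, defined almost everywhere. It depends continuously on $p$ in $L^1$, by the second assertion of Lemma \ref{ThFormula}. We first show that a shortest path cannot change $\psi$ unless the term $\int|v|^2$ contributes to its action.

\begin{lemma}\label{ThRigidity}
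Let $p_0,p_1$ be points of the completion at distance $a$, with $\psi_0\neq\psi_1$. Consider the sequences of piecewise smooth paths whose actions tend to $a^2$, and whose endpoints tend to $p_0,p_1$ and equal them when these are smooth diffeomorphisms. If $\int_0^1\!\int_M|v|^2\to0$ along all such sequences, then no shortest path joins $p_0$ to $p_1$.
\end{lemma}
\begin{proof}
Suppose that $p_t$ is a shortest path with constant speed, and fix an integer $m$. Choose paths $\varphi^k_t$ as in the statement, with $\varphi^k_{i/m}\to p_{i/m}$ and with action tending to $a^2/m$ on each interval $[i/m,(i+1)/m]$. Let $[t,t']$ be one of these intervals. Write $\psi_t^k=(\varphi_t^k)^{-1}$ and $\theta_k=\varphi^k_{t'}\circ\psi^k_t$.

We apply \eqref{EqGoodSet} to the flow between $t$ and $t'$, rescaled to unit time. It gives sets $A_k$ with $|M\setminus A_k|\leq4a^2/m^2+o(1)$, on which the Jacobian of this flow stays at least $1/4$. In particular
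\[
\int_{A_k}|\theta_k-\id|^2\leq4\int_0^1\!\!\int_M|v^k|^2\longrightarrow0.
\]
Since $\psi^k_t=\psi^k_{t'}\circ\theta_k$, every continuous $u:M\to\R^N$ satisfies
\[
\int_{A_k}|\psi^k_t-\psi_{t'}|\leq4\|\psi^k_{t'}-u\|_{L^1}+\int_{A_k}|u\circ\theta_k-u|+\|u-\psi_{t'}\|_{L^1}.
\]
Letting $k\to\infty$ and then $u\to\psi_{t'}$ gives $\int_{A_k}|\psi_t-\psi_{t'}|\to0$. It follows that $|\{\psi_t\neq\psi_{t'}\}|\leq4a^2/m^2$. Summing over the intervals, $|\{\psi_0\neq\psi_1\}|\leq4a^2/m$ for every $m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThNoGeodesic}]
(a) The complement of the cut locus of a point is open and has full measure. Contract it along geodesics into a small ball. On each compact subset this contraction extends to an isotopy of $M$, so it defines a Lusin braid. Two different points give $\beta_0,\beta_1$ whose maps have disjoint images. Let $p_0,p_1$ be their classes, and let $(\Psi_i,K_i)$ be $\ep$-models.

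\emph{Lower bound: } By \eqref{EqSphere}, the map $\varphi\mapsto\sqrt{\Jac\varphi}\in L^2$ extends continuously to the completion. The Jacobian of the endpoint of $\Psi_i^{-1}$ has integral less than $\ep$ outside $\psi_i(K_i)$, and these two sets are disjoint. So the images of $p_0$ and $p_1$ in $L^2$ are orthogonal. Paths whose endpoints tend to $p_0,p_1$ therefore have action at least
\begin{equation}\label{EqQuarter}
\int_0^1\!\!\int_M|v|^2+\frac{\pi^2}4|M|-o(1).
\end{equation}

\emph{Upper bound: } The class $\Theta=\Psi_1^{-1}\Psi_0$ satisfies $\theta(K_0)\cap K_1=\emptyset$. We may assume that it is smooth, after a small perturbation. Choose open sets $O_i\supset K_i$ with $\theta(O_0)\cap O_1=\emptyset$. Let $S=S_\delta$ be the expansion in \eqref{EqExpansion} for $U=M$, and let $Q=\bigcup_iB(c_i,\delta r_i)$. For small $\delta$, we have $|Q|<\ep$ and $|M\setminus s(Q)|<2\ep$. Choose finite unions of disjoint closed balls
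\[
B^0\subset O_0\setminus\overline Q,\qquad B^1\subset\theta^{-1}(O_1\cap s(Q)),
\]
with $|M\setminus B^0|<4\ep$ and $|M\setminus\theta(B^1)|<4\ep$. These two sets are disjoint. The map equal to $\id$ on $B^0$ and to $s^{-1}\theta$ on $B^1$ is an embedding, since $s^{-1}\theta(B^1)\subset Q$.

As $n\geq2$, the braid of $S^{-1}\Theta$ on the centers of $B^1$ has a representative which avoids the centers of $B^0$. Add constant strands at the latter. Lemma \ref{ThBalls} then gives $\Theta_1$ such that $\Theta_1\simeq1$ on $B^0$ and $\Theta_1\simeq S^{-1}\Theta$ on $B^1$. The second relation means that $S\Theta_1\Theta^{-1}\simeq1$ on $\theta(B^1)$. By Proposition \ref{ThUpper},
\[
\ell(\Theta)\leq\ell(S)+\ell(\Theta_1)+\ell(S\Theta_1\Theta^{-1})\leq\frac\pi2|M|^{1/2}+C\sqrt\ep.
\]
Thus the distance is $\frac\pi2|M|^{1/2}$, and \eqref{EqQuarter} shows that Lemma \ref{ThRigidity} applies.

(b) The lower bound is a version of the cone argument of \cite{GNV}. Let $d_M$ be the distance of $M$ and $\rho=\min_xd_M(x,\varphi(x))>\pi$. Along a path from $\id$ to $\varphi$, set
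\[
z_t(x)=f_t(x)\exp\Big(i\pi\min\big\{d_M(x,\varphi_t(x))/\rho,\,1\big\}\Big).
\]
This curve joins $1$ to $-1$ on the sphere of radius $|M|^{1/2}$ in $L^2(M,\mathbb C)$, and
\[
|\partial_tz_t|^2\leq(\partial_tf_t)^2+(\pi/\rho)^2f_t^2|\partial_t\varphi_t|^2.
\]
The action is therefore at least $\pi^2|M|+(1-\pi^2/\rho^2)\int_0^1\!\int_M|v|^2$. Proposition \ref{ThVolume} with $U=M$ gives $\dist(\id,\varphi)\leq\pi|M|^{1/2}$. So equality holds, and Lemma \ref{ThRigidity} applies again.
\end{proof}

A similar argument shows that the constant in Proposition \ref{ThVolume} is optimal on every manifold.

\begin{corollary}
The diameter of $\Diff_0(M)$ for \eqref{EqDist} is exactly $\pi|M|^{1/2}$.
\end{corollary}
\begin{proof}
Only the lower bound remains. Fill $M$ up to a volume $\ep$ by finitely many small disjoint balls. In normal coordinates on each ball, let $\varphi^k$ rotate the sphere of radius $\tau$ by the angle $k\alpha(\tau)$ in a fixed plane, where $\alpha$ is a bump function. We can arrange that $|\Jac\varphi^k-1|\leq\ep$ for all $k$, and that $|D\varphi^k|\to\infty$ outside a set of volume $2\ep$.

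Take a path from $\id$ to $\varphi^k$ of action at most $\pi^2|M|+1$, and let $A$ be the set where $f_t>\ep$ for all $t$. Gronwall's lemma and a change of variables give $\int_A(\log^+|D\varphi^k|)^2\leq C\ep^{-2}$. Hence $|A|\leq3\ep$ for large $k$, independently of the path.

Let $\tilde f_t(x)$ equal $f_t(x)$ until this first reaches $\ep$, and $2\ep-f_t(x)$ afterwards. Then $|\partial_t\tilde f_t|=|\partial_tf_t|$ and $\|\tilde f_t\|_{L^2}\geq(1-2\ep)|M|^{1/2}$. Moreover $\tilde f_0=1$ and $\|\tilde f_1+1\|_{L^2}\leq C\sqrt\ep$. By radial projection and \eqref{EqSphere}, the path has length at least $(1-2\ep)|M|^{1/2}(\pi-C\sqrt\ep)$.
\end{proof}

\section{Perspectives}
We have described the completion and its distance on every closed manifold of dimension at least two. On surfaces, the description relies on the Lusin property in Definition \ref{DefLusin}, and a pointwise criterion like the one for $n\geq3$ would be of interest. We do not know whether smooth pairs without a shortest path exist on every manifold, or at arbitrarily small distance. The proof of Theorem \ref{ThNoGeodesic} indicates that a relaxed problem with minimizers must charge for volume created and destroyed at small scales, and the exact form of this cost is open. One can also ask for the completion for the $H^s$ metrics with $1<s<n/2+1$. There, sets of codimension two have positive capacity, and our proof of Lemma \ref{ThCone} does not apply.

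\appendix
\section{Squeezing the support}\label{SecAppendix}

The idea of squeezing a set, moving it cheaply and expanding it again comes from \cite{JM}. The first two lemmas refine the radial construction and the scaling argument of \cite{BM}.

\begin{lemma}[Radial maps]\label{ThRadial}
Let $B=B(c,r)$, and let $\zeta$ be a smooth increasing diffeomorphism of $[0,1]$ which is linear near $0$. Let $R_\zeta$ be the radial map of $B$ which, in normal coordinates, acts on $|x|^n/r^n$ by $\zeta$. For every compact set $L\subset B$, there is a radial isotopy supported in $B$, of action at most $\frac{\pi^2}4(1+Cr)|B|$, whose endpoint equals $R_\zeta$ on $L$.

In particular, for $0<\delta<1/2$ there is such an isotopy, called an \emph{expansion} of $B$, which maps $B(c,\delta r)$ onto $B(c,(1-\delta)r)$.
\end{lemma}
\begin{proof}
Let $\gamma_t$ be the constant speed great circle arc from $1$ to $\sqrt{\zeta'}$ in the unit sphere of $L^2(0,1)$. It consists of positive functions and has length less than $\pi/2$. Set $\zeta_t(\tau)=\int_0^\tau\gamma_t^2$. Then $R_{\zeta_t}$ is a smooth isotopy of $\overline B$, with Euclidean Jacobian $\gamma_t^2(|x|^n/r^n)$. Its velocity $v_t$ is radial, hence curl free, and vanishes on $\partial B$. In the Euclidean metric we thus have
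\[
\frac14\int_B|\nabla v_t|^2=\frac14\int_B(\dv v_t)^2=|B|\int_0^1(\partial_t\gamma_t)^2\ud\tau<\frac{\pi^2}4|B|.
\]
Multiply $v_t$ by a radial cutoff which vanishes near $\partial B$ and equals $1$ outside a thin boundary layer. Since $v_t=0$ on $\partial B$, this changes $v_t$ arbitrarily little in $H^1$. For a thin enough layer, it does not affect the trajectories starting in $L$. By Poincar\'e's inequality, adding $\int|v_t|^2$ and returning to the metric of $M$ costs a factor at most $1+Cr$.

For the expansion, take $\zeta(\delta^n)=(1-\delta)^n$ and $L=\overline B(c,\delta r)$.
\end{proof}

\begin{lemma}[Small balls]\label{ThSmallBall}
If $\Phi$ is supported in a ball $B$, then $\ell(\Phi)\leq C|B|^{1/2}$.
\end{lemma}
\begin{proof}
Let $L\subset B$ be a closed concentric ball containing the support, and let $v_t$ be the velocity. For $0<\lambda<1$, Lemma \ref{ThRadial} gives $S$ with $\ell(S)\leq C|B|^{1/2}$ and $s(x)=\lambda x$ on $L$. The conjugate $S\Phi S^{-1}$ is generated by $\lambda v_t(\cdot/\lambda)$, whose $H^1$ norm is $O(\lambda^{n/2})$. Let $\lambda\to0$.
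\end{proof}

The last two lemmas use that codimension two is negligible for $H^1$. Precisely, let $\Sigma$ be a finite union of compact submanifolds of codimension at least two. Logarithmic cutoffs give smooth functions which equal $1$ near $\Sigma$, are supported in a prescribed neighborhood of $\Sigma$, and have arbitrarily small $H^1$ norm.

\begin{lemma}[Making holes]\label{ThHoles}
Let $\Phi$ be supported in $V$, let $F\subset V$ be finite and let $\ep>0$. Then $\Phi=\Theta\Phi'$, where $\ell(\Theta)<\ep$ and $\Phi'$ is supported in $V\setminus F$.
\end{lemma}
\begin{proof}
Let $\varphi_t$ be a representative supported in $V$, with velocity $v_t$. Take $\chi$ equal to $1$ near $F$, and let $\theta_t$ be the flow of $(\chi\circ\varphi_t^{-1})v_t$. It is supported in $V$, and $\theta_t=\varphi_t$ near $F$. So $\theta_t^{-1}\varphi_t$ is supported in $V\setminus F$. The length of $\theta_t$ is at most $\|\chi\|_{H^1}$ times a constant depending on the isotopy $\varphi_t$, and can be made less than $\ep$.
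\end{proof}

A hypersurface has positive capacity. However, a conical piece of it can be swept up by a moving front of codimension two, much as in the compression waves of \cite{MM}.

\begin{lemma}[Sweeping a cone]\label{ThCone}
Let $\kappa:\{|x|<3\}\to M$ be a chart and $Y=\kappa(\{|x|\leq1,\ x_1\cdots x_n=0\})$. For every $\ep>0$ there is an open set $W\supset Y$ such that $\ell(\Phi)<\ep$ for all $\Phi$ supported in $W$.
\end{lemma}
\begin{proof}
We work in the chart. The set $\Sigma=\{|x|=1,\ x_1\cdots x_n=0\}$ is a finite union of spheres of codimension two. Take $\chi$ supported in $\{|x|<2\}$ and equal to $1$ on $\Sigma$. Let $S$ be the class of the flow of
\[
v_t(x)=-\chi(e^tx)\,x,\qquad0\leq t\leq T.
\]
By scaling, $\|v_t\|_{H^1}\leq C_\kappa e^{-nt/2}\|\chi\|_{H^1}$. We can thus choose $\chi$ so that $\ell(S)<\ep/3$ for all $T$.

For $x\in\Sigma$, the curve $e^{-t}x$ is a trajectory. The flow fixes the origin and preserves each ray together with its order. Hence $s(Y)\subset\{|x|\leq e^{-T}\}$. Let $B$ be a ball centered at $\kappa(0)$ for which the bound of Lemma \ref{ThSmallBall} is less than $\ep/3$. Choose $T$ so that $s(Y)\subset B$, and set $W=s^{-1}(B)$. If $\Phi$ is supported in $W$, then $S\Phi S^{-1}$ is supported in $B$, and $\ell(\Phi)\leq2\ell(S)+\ell(S\Phi S^{-1})<\ep$.
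\end{proof}

\end{document}
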